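\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\eps}{\epsilon}
\allowdisplaybreaks

\title{First-order convergence of the immersed boundary method for elastic curves and surfaces transported by Navier--Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We analyze Peskin's immersed boundary method for a closed, nonlinearly elastic curve in two dimensions, or surface in three, carried by the Navier--Stokes flow that it drives. The scheme is fully discrete. It uses a staggered grid of size $h$, linear parametric finite elements, and a discrete delta function of width $O(h)$. The transporting velocity has a kink which the grid does not resolve, so the error in the energy norm cannot in general be smaller than $h^{1/2}$. We prove that the method is nevertheless first-order accurate, in Lebesgue norms of the velocity and of the position, as long as the exact solution is piecewise smooth. The bound has no logarithmic loss. The proof is a duality argument in which the kinks of both the exact and the adjoint velocity are moved away from a Lipschitz truncation of the numerical interface.
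\end{abstract}

\section{Introduction}

This paper concerns the numerical transport of an interface by a velocity field which the interface itself generates. Let $d\in\{2,3\}$ and $\T=\R^d/\Z^d$, and let $M\subset\R^d$ be a smooth closed connected hypersurface. An elastic curve or surface $Y(\cdot,t):M\to\R^d$, immersed in a periodic fluid of unit density and viscosity, satisfies
\begin{align}
\partial_tY&=U\circ Y,\label{eq:transport}\\
\partial_tU+U\cdot\nabla U-\Delta U+\nabla P&=\int_MF(s,t)\,\delta(\cdot-Y(s,t))\,ds,\qquad\dv U=0.\label{eq:NS}
\end{align}
The force $F$ is the negative first variation of an elastic energy $\int_MW(\nabla Y)$.

Bai, Garcke and Veerapaneni \cite{BGV} proved convergence of a fully discrete parametric finite element method for \eqref{eq:transport} when $U$ is a prescribed smooth field in the plane and the degree is at least three. Their motivation is coupled problems, including fluid--structure interaction, and they name coupled problems and surfaces as the next goals. They have since treated two-phase Stokes flow on fitted meshes \cite{BGV2}. Convergence of the original Barrett--Garcke--N\"urnberg schemes for mean curvature flow was proved in \cite{Rao,Li1,Li2}. In none of these works is the velocity computed on a mesh that cuts the interface.

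The standard method for \eqref{eq:transport}--\eqref{eq:NS} does exactly that. Peskin's immersed boundary (IB) method \cite{P72,P02} computes the velocity on a fixed Cartesian grid and couples it to a piecewise linear interface through a discrete delta function. For thin elastic structures it is observed to be first-order accurate \cite{LP,GP}, but the published theory covers only simplified problems.

Mori \cite{Mori} proved convergence for the stationary planar Stokes problem with a given force on a given curve, and for a small-amplitude dynamic model. The stationary theory was extended by Liu and Mori \cite{LM1,LM2}, and to finite elements by Saito and Sugitani \cite{SS}. Tong \cite{Tong} estimated the error of regularizing the delta function in planar Stokes flow, without discretization. Milewski and Peskin \cite{MP} proved convergence for one elastically bound particle in a planar Navier--Stokes fluid. For stability we refer to \cite{NFGK,BG,HP}, and for well-posedness to \cite{LT,MRS,GKMS,TW}.

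We prove that the IB method is first-order accurate for the full problem, in two and three dimensions (Theorem \ref{thm:main}). We know of no earlier proof of this for the classical method in a Navier--Stokes fluid, in either dimension.

The main difficulty is that $\nabla U$ jumps across the interface. The proof has to balance the following effects.
\begin{itemize}
\item Instability: interpolating across the kink causes an $O(1)$ error in the derivative of the interface velocity. We therefore compare with a field whose kink lies a few cells outside the \emph{numerical} interface. Comparison objects that depend on the numerical solution also underlie the projection error of \cite{BL,BGV}. The idea of moving a kink comes from the weak--strong uniqueness proof of Fischer and Hensel \cite{FH}.
\item Instability: an energy error of size $\sqrt h$ does not keep the numerical interface Lipschitz, or even embedded. We follow instead a Lipschitz truncation of it. Unlike the usual truncation \cite{AF}, ours depends Lipschitz continuously on its argument, so it can be differenced in time. In three dimensions many markers may also gather in one cell. The resulting term is exactly critical, and we remove it by modifying the energy.
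\item Stability: if the kink of the test function is moved in the same way, then every grid error and every nonlinear error term becomes a product of two factors of size $\sqrt h$ (Lemma \ref{lem:step}).
\item Stability: the adjoint of the linearized problem is parabolic on the interface. It has Lipschitz velocities for rough data (Lemma \ref{lem:dual}), which is what such products require.
\end{itemize}

Section \ref{sec:scheme} states the scheme and the theorem, and Section \ref{sec:prelim} collects the tools. Section \ref{sec:stab} proves the energy estimate. Section \ref{sec:proof} contains the duality argument. Four lemmas are proved in the appendices.

\section{Numerical scheme and the main theorem}\label{sec:scheme}

For functions on $M$, $\nabla$ is the tangential gradient. Given a stress $\sigma:\R^{d\times d}\to\R^{d\times d}$, the force is defined by $\int_MF\cdot\psi=-\int_M\sigma(\nabla Y):\nabla\psi$. We make three assumptions.
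\begin{itemize}
\item[(A1)] $Y$ is smooth on $M\times[0,T]$ and embeds $M$ in $\T$. Its image $\Gamma(t)$ separates $\T$ into two domains $\Omega^\pm(t)$. The velocity $U$ is continuous, and $U,P$ are smooth in $(x,t)$ up to the interface from either side.
\item[(A2)] $W$ is smooth on an open set $\mathcal O$ containing all values of $\nabla Y$. There are $\Lambda,\lambda_0>0$ such that $|\sigma(B)|\le\Lambda(1+|B|)$ and $W(B'|B):=W(B')-W(B)-\sigma(B):(B'-B)$ satisfies
\[
W(B'|B)\le\tfrac\Lambda2|B'-B|^2\quad\text{for all }B,B',\qquad W(B'|B)\ge\lambda_0|B'-B|^2\quad\text{if }B\in\mathcal O .
\]
\item[(A3)] The kernel $\varphi:\R\to\R$ is Lipschitz and compactly supported, with $\sum_{j\in\Z}\varphi(r-j)=1$ and $\sum_{j\in\Z}(r-j)\varphi(r-j)=0$ for all $r$.
\end{itemize}
By (A2), $\sigma=DW$ on $\mathcal O$. This assumption holds for every smooth, uniformly convex $W$ with bounded Hessian. It also holds for the Hookean law $W(B)=\frac12(|B|-r_0)^2$ with rest length $r_0\ge0$ if $|\nabla Y|>r_0$, because $0\le|B'|-B':B/|B|\le|B'-B|^2/(2|B|)$. Assumption (A3) holds for Peskin's four-point kernel \cite{P02} and for centered B-splines of positive degree.

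Let $M_k$ be a shape-regular polyhedral approximation of $M$, with vertices $s_j\in M$ and mesh size $k$. Let $S_k$ be the space of continuous piecewise linear maps $M_k\to\R^d$, with nodal interpolation $I_k$ and tangential gradient $\nabla_k$. Functions on $M_k$ are identified with their lifts to $M$ under the closest point projection, which is assumed to be bijective.

The fluid is discretized on the staggered grid of \cite{HW}. Let $1/h$ be an integer and $\mathbf e_i$ the unit vectors. A grid function $\phi$ has periodic components $\phi_i$ on $\mathbb G_i=h(\Z^d+\mathbf e_i/2)$, and sums over the grid run over one period. Put $(\phi,\phi')_h=h^d\sum_i\sum_{\mathbb G_i}\phi_i\phi_i'$, and let $\nabla_h\phi$ consist of the forward difference quotients $\partial_j^+\phi_i$. Define
\begin{gather*}
V_h=\Big\{\phi:\ \sum_i\big(\phi_i(x+\tfrac h2\mathbf e_i)-\phi_i(x-\tfrac h2\mathbf e_i)\big)=0\ \text{ for all }x\in h\Z^d\Big\},\\
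(J\phi)_i(y)=\sum_{x\in\mathbb G_i}\phi_i(x)\prod_{j=1}^d\varphi\Big(\frac{y_j-x_j}h\Big),\\
b_h(\phi',\phi'',\phi)=-h^d\sum_{i,j}\sum_{x\in\mathbb G_i}\big((Q\phi')_j(Q\phi'')_i\big)(x+\tfrac h2\mathbf e_j)\,\partial_j^+\phi_i(x).
\end{gather*}
In $J$ the kernel is periodized, and $Q$ is multilinear interpolation. The form $b_h$ is the usual conservative convection term. Summation by parts gives $b_h(\phi',\phi,\phi)=0$ for $\phi'\in V_h$.

Let $t_n=n\tau$ and $X^0=I_kY(0)$, and let $u^0$ be the orthogonal projection onto $V_h$ of the grid values of $U(0)$. Fix $\vartheta\in\{0,1\}$ and write $J^n\phi=I_k(J\phi\circ X^n)$. The IB method finds $u^{n+1}\in V_h$ and $X^{n+1}\in S_k$ such that, for all $\phi\in V_h$,
\begin{gather}
\Big(\frac{u^{n+1}-u^n}\tau,\phi\Big)_h+b_h(u^n,u^{n+\vartheta},\phi)+(\nabla_hu^{n+1},\nabla_h\phi)_h+\int_{M_k}\Sigma^n:\nabla_kJ^n\phi=0,\label{eq:s1}\\
X^{n+1}=X^n+\tau J^nu^{n+1},\qquad\Sigma^n=\sigma(\nabla_kX^n)+\vartheta\Lambda\nabla_k(X^{n+1}-X^n).\label{eq:s2}
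\end{gather}
The last term in \eqref{eq:s1} spreads the nodal elastic forces to the grid with the discrete delta function. The choice $\vartheta=0$ is the classical scheme with explicit force and convection. The choice $\vartheta=1$ is linearly implicit, and for $W=\frac12|B|^2$, $\Lambda=1$ it treats the force as in \cite{NFGK}. In both cases $u^{n+1}$ solves a coercive linear system.

\begin{theorem}[First-order convergence of the IB method]\label{thm:main}
Assume {\rm(A1)--(A3)} and let $c_0>0$. There are $h_0,c_1>0$ with the following property. Suppose that $h\le h_0$, $k\le c_0h$ and $\tau\le c_0h$, and that $\tau\le c_1h^{d-1}$ if $\vartheta=0$. Let
\[
1\le a<\frac d{d-1},\qquad1\le b<\frac{d-1}{d-2},\qquad\alpha>\frac d2-1,
\]
where every finite $b$ is allowed if $d=2$. Then, with sums and maxima over $0<t_n\le T$,
\begin{multline}\label{eq:main}
\Big(\tau\sum_n\|Ju^n-U(t_n)\|_{L^a(\T)}^2\Big)^{1/2}+\Big(\tau\sum_n\|X^n-Y(t_n)\|_{L^b(M)}^2\Big)^{1/2}\\
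+\max_n\|X^n-Y(t_n)\|_{H^{-\alpha}(M)}\le Ch .
\end{multline}
Moreover,
\begin{multline}\label{eq:main2}
\Big(\tau\sum_n\|\nabla(Ju^n-U(t_n))\|_{L^2(\T)}^2\Big)^{1/2}\\
+\max_n\big(\|Ju^n-U(t_n)\|_{L^2(\T)}+\|X^n-Y(t_n)\|_{H^1(M)}\big)\le Ch^{1/2}.
\end{multline}
The constant $C$ is independent of $h$, $k$ and $\tau$.
\end{theorem}

\begin{remark}
Interpolating between \eqref{eq:main} and \eqref{eq:main2} gives the following rates for every $\theta>0$. If $d=2$, the velocity error in $L^2_tL^2_x$ and the position error in $L^\infty_tL^2_s$ and $L^2_tL^\infty_s$ are $O(h^{1-\theta})$. If $d=3$, the position error in $L^2_tL^2_s$ is $O(h^{1-\theta})$ and the velocity error in $L^2_tL^2_x$ is $O(h^{5/6-\theta})$.
\end{remark}

\begin{remark}
Suppose $\varphi\in C^{1,1}$ and $F$ is not everywhere normal to $\Gamma$, so that $\nabla U$ jumps. Then the gradient bound in \eqref{eq:main2} is sharp. Indeed, on a cube of a few cells, $Ju^n$ lies in a space of $C^{1,1}$ functions of fixed dimension. By scaling, $\nabla Ju^n$ is either far from $\nabla U$ in mean square or Lipschitz with constant $C/h$. In both cases each of the roughly $h^{1-d}$ cubes along the jump contributes at least $ch^d$ to the squared error. The rate in \eqref{eq:main} is the one seen in computations, but we prove no matching lower bound for it.
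\end{remark}

\begin{remark}
The ratios $k/h$ and $\tau/h$ may be arbitrarily small, and $T$ need not be small. Nothing is assumed about the quality of the moving mesh.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\T)$. For grid functions, $\|\phi\|^2=(\phi,\phi)_h$ and $\|\phi\|_1^2=\|\phi\|^2+\|\nabla_h\phi\|^2$. We use $(\nabla v)_{ij}=\partial_jv_i$. From now on $\delta f^n=f^{n+1}-f^n$. The unit normal $\nu$ points into $\Omega^+$, and $[f]=f^+-f^-$ is the jump across $\Gamma$. The position error is
\[
e^n=X^n-Y^n,\qquad Y^n=I_kY(t_n).
\]
The symbols $\lesssim$ and $O(\cdot)$ hide constants independent of $h,k,\tau$ and $n$.

Fix $p\in(d,\infty)$, and put $p'=p/(p-1)$ and $p^*=2p/(p-2)$. Then $1/p'=1/2+1/p^*$ and $H^1(\T)\subset L^{p^*}(\T)$. Also $H^1(M)\subset L^a(M)$ for all finite $a$.

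The field $G=\partial_tU+U\cdot\nabla U$ is bounded and equals $\Delta U-\nabla P$ in $\Omega^\pm$. For $\psi\in H^1(\T)^d$,
\begin{equation}\label{eq:weak}
(\nabla U,\nabla\psi)-(P,\dv\psi)+(G,\psi)=\int_MF\cdot\psi\circ Y .
\end{equation}
Since the derivatives of $U$ jump only across $\Gamma(t)$, for $|t'-t|\le\tau$ we have
\begin{equation}\label{eq:Utime}
\|U(t')-U(t)-(t'-t)\partial_tU(t)\|_{L^a}\lesssim\tau^{1+1/a},\qquad\|\nabla U(t')-\nabla U(t)\|\lesssim\sqrt\tau .
\end{equation}

\subsection{Lifts and interpolations}

Let $B_1,B_2$ be the centered linear and quadratic B-splines. Define $R\phi$ like $J\phi$, but use for the $i$th component the kernel $B_2$ in direction $i$ and $B_1$ in the other directions. Define $\Pi^*\phi$ with the roles of $B_1$ and $B_2$ exchanged, and define $\Pi$ by $(\Pi v,\phi)_h=(v,\Pi^*\phi)$. Since $B_2'(r)=B_1(r+\frac12)-B_1(r-\frac12)$, the operator $R$ maps $V_h$ to divergence-free fields, and $\Pi$ maps divergence-free fields to $V_h$; compare \cite{BSV}.

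All these operators are local, are stable in $L^a$ and $W^{1,a}$, and reproduce affine fields. Let $\mathsf D\phi(y)$ be the maximum of $|\nabla_h\phi|$ over the grid points within $Ch$ of $y$, for a large fixed $C$. For $\mathcal J,\mathcal J'\in\{J,Q,R,\Pi^*\}$,
\begin{equation}\label{eq:local}
|\mathcal J\phi-\mathcal J'\phi|+h|\nabla\mathcal J\phi|\lesssim h\,\mathsf D\phi,\qquad\|\mathcal J\Pi v-v\|_{L^a}\lesssim h\|\nabla v\|_{L^a}.
\end{equation}
We measure oscillation at the grid scale by $\omega(f)^2=h^{-d}\iint_{|x-y|\le Ch}|f(x)-f(y)|^2$.

\begin{lemma}\label{lem:grid}
For $v,v'\in H^1(\T)^d$ and grid functions $\phi,\phi'$,
\begin{align}
|(\nabla_h\Pi v,\nabla_h\phi)_h-(\nabla v,\nabla R\phi)|&\lesssim\omega(\nabla v)\|\phi\|_1,\label{eq:g1}\\
|(\nabla_h\Pi v,\nabla_h\Pi v')_h-(\nabla v,\nabla v')|&\lesssim\omega(\nabla v)\,\omega(\nabla v'),\label{eq:g2}\\
\|\nabla(\mathcal J\Pi v-v)\|&\lesssim\omega(\nabla v),\label{eq:g3}\\
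|b_h(\Pi U,\Pi U,\phi)+(U\otimes U,\nabla R\phi)|&\lesssim h\|\phi\|_1,\label{eq:g4}\\
|b_h(\phi,\phi',\Pi v)+(\Pi^*\phi'\otimes\Pi^*\phi,\nabla v)|&\lesssim h\big(\|\phi\|_1\|\phi'\|+\|\phi\|\|\phi'\|_1\big)\|\nabla v\|_{L^\infty}.\label{eq:g5}
\end{align}
\end{lemma}

\begin{proof}
There are kernels $\kappa_{ij},\kappa_{ij}'$, tensor products of shifted B-splines at scale $h$, such that
\[
\partial_j^+(\Pi v)_i(x)=\int\kappa_{ij}(y-x)\partial_jv_i(y)\,dy,\qquad\partial_j(R\phi)_i(y)=h^d\sum_x\kappa'_{ij}(y-x)\partial_j^+\phi_i(x).
\]
They are probability densities, and $h^d\sum_x\kappa_{ij}(y-x)=1$. The difference in \eqref{eq:g1} is the sum of the terms $h^d\partial_j^+\phi_i(x)\int(\kappa_{ij}-\kappa'_{ij})(y-x)\partial_jv_i(y)\,dy$. The difference in \eqref{eq:g2} is $-h^d$ times the sum of the covariances of $\partial_jv_i$ and $\partial_jv'_i$ under $\kappa_{ij}(\cdot-x)$. The Cauchy--Schwarz inequality gives both bounds.

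For \eqref{eq:g3}, subtract near each cell an affine field whose gradient is the local mean of $\nabla v$. For \eqref{eq:g4} and \eqref{eq:g5}, insert the two kernel formulas and freeze the other factors on the support of each kernel, using \eqref{eq:local}.
\end{proof}

On a simplex of diameter $k'$ we have $|\nabla_k\psi-\nabla\psi|\lesssim k'|\nabla\psi|$ and $|\nabla_kI_kY-\nabla Y|\lesssim k'$. The ratio of the surface measures of $M_k$ and $M$ is $1+O(k'^2)$; see \cite{DE}. Hence the functional $\ell^n(\psi)=-\int_{M_k}\sigma(\nabla_kY^n):\nabla_k\psi$ satisfies
\begin{equation}\label{eq:ell}
\Big|\ell^n(\psi)-\int_MF(t_n)\cdot\psi\Big|\lesssim k\|\nabla\psi\|_{L^1(M)},\qquad\psi\in S_k .
\end{equation}
On the patch of a vertex, the same argument bounds the value of $\ell^n$ at a nodal basis function by a constant times the measure of the patch. It applies equally to $\delta\ell^n/\tau$. Expanding in a locally supported dual basis gives functions $F_k^n$ with
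\begin{equation}\label{eq:Fk}
\ell^n(\psi)=\int_MF_k^n\cdot\psi\quad(\psi\in S_k),\qquad\|F_k^n\|_{L^\infty}+\tau^{-1}\|\delta F_k^n\|_{L^\infty}\lesssim1 .
\end{equation}
Finally, by (A2), for $B$ in a compact subset of $\mathcal O$ and all $B'$,
\begin{equation}\label{eq:sigma}
|\sigma(B')-\sigma(B)|\lesssim|B'-B|,\qquad|\sigma(B')-\sigma(B)-D^2W(B)(B'-B)|\lesssim|B'-B|^2 .
\end{equation}

\subsection{Lipschitz truncation and shifted velocity fields}

\begin{lemma}\label{lem:trunc}
For each $\mu\in(0,1]$ there is a map $\mathcal T$ on the Lipschitz functions $M\to\R^d$ such that $\mathcal T0=0$ and, with constants independent of $\mu$,
\begin{gather*}
\|\mathcal Te\|_{W^{1,\infty}}\lesssim\mu+\|e\|_{L^2},\qquad\|\mathcal Te\|_{H^1}\lesssim\|e\|_{H^1},\qquad|\{\mathcal Te\ne e\}|\lesssim\mu^{-2}\|e\|_{H^1}^2,\\
\|\mathcal Te-\mathcal Te'\|_{L^a}\lesssim\|e-e'\|_{L^a}\qquad(1<a<\infty).
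\end{gather*}
\end{lemma}
\begin{proof}
See Appendix \ref{app:trunc}.
\end{proof}

Let $H_t$ be the heat semigroup on $M$. Near $\Gamma(t)$ use the coordinates $x=Y(s,t)+r\nu(s,t)$. Extend a function $g:M\to\R^d$ to $\T$ by
\[
\xi(x)=\chi(r)(H_{r^2}g)(s),
\]
where $\chi$ is a fixed cutoff equal to one near zero. Then $\xi\circ Y=g$. The Gaussian bounds for the heat kernel and its derivatives give, for $1\le a\le\infty$,
\begin{equation}\label{eq:ext}
\|\xi\|_{L^a}+\|r\nabla\xi\|_{L^a}\lesssim\|g\|_{L^a},\qquad\|\nabla\xi\|_{L^a}+\|r\nabla^2\xi\|_{L^a}\lesssim\|g\|_{W^{1,a}} .
\end{equation}
We call $g$ \emph{small} if its $W^{1,\infty}$ norm is below a fixed constant which ensures $\|\nabla\xi\|_{L^\infty}\le\frac14$ for all $t$. Then the maps $\Phi_\theta=\mathrm{id}+\theta\xi$, $0\le\theta\le1$, are uniformly bi-Lipschitz. We write $\Phi=\Phi_1$. Integration along segments gives
\begin{equation}\label{eq:comp}
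\|\psi\circ\Phi_\theta-\psi\|_{L^{p'}}\lesssim\|g\|_{H^1}\|\nabla\psi\|,\qquad\|\psi\circ\Phi_\theta-\psi\|\lesssim\|g\|_{H^1}\|\nabla\psi\|_{L^p}.
\end{equation}

A field $v=v^\flat+v^\sharp$ is \emph{admissible} at time $t$ if both parts are divergence free, $v^\flat\in W^{2,p}(\T)$, and $v^\sharp\in W^{1,p}(\T)\cap W^{2,p}(\Omega^+(t))$ vanishes in $\Omega^-(t)$. Put $\tn v=\|v^\flat\|_{W^{2,p}(\T)}+\|v^\sharp\|_{W^{2,p}(\Omega^+)}$. This norm controls $\|v\|_{W^{1,\infty}}$.

Such decompositions come from an operator $E_t$ which extends divergence-free fields from $\Omega^-(t)$ to $\T$ and is bounded in $W^{j,p}$ for all $j\ge1$. At $t=0$, take Stein's extension and correct its divergence in $\Omega^+(0)$ by Bogovski\u\i's operator \cite[Section III.3]{Galdi}. For $t>0$, conjugate by the Piola transform of a smooth family of diffeomorphisms $\Psi_t$ with $\Psi_t\circ Y(0)=Y(t)$. We set $U^\flat=E_tU$, which is smooth in $(x,t)$.

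The \emph{shift} of $v$ by a small $g$ is
\[
\tilde v=v+z,\qquad(v^\sharp+z)\circ\Phi=\frac{\nabla\Phi\,v^\sharp}{\det\nabla\Phi}.
\]
The correction $z=z[t,g,v^\sharp]$ is linear in $v^\sharp$.

\begin{lemma}\label{lem:shift}
Let $v$ be admissible, let $g,g'$ be small, and put $\gamma=\|g\|_{H^1}$. Then $\tilde v$ is divergence free, $\tilde v=v^\flat$ on $\Phi(\Omega^-)$, and $\|\tilde v\|_{W^{1,\infty}}\lesssim\tn v$. Furthermore,
\begin{gather}
\|\tilde v\circ\Phi-v\|_{H^1}\lesssim\gamma\tn v,\qquad\omega(\nabla\tilde v)\lesssim(\sqrt h+\gamma)\tn v,\qquad\|z\|\lesssim\gamma\|v^\sharp\|_{W^{1,p}},\label{eq:sh1}\\
\|\nabla v\circ\Phi_\theta-\nabla v\|+\|\nabla z\|\lesssim\big(\gamma+\|g\|_{L^1}^{1/2}\big)\tn v,\label{eq:sh2}\\
\|z[t,g,v^\sharp]-z[t,g',v^\sharp]\|_{L^a}\lesssim\|g-g'\|_{L^a}\tn v.\label{eq:sh3}
\end{gather}
If $v(t)$ is admissible for each $t$, with $\tn{v(t)}$ and $\|\partial_tv^\sharp\|_{L^p}$ bounded by $D$, then
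\begin{equation}\label{eq:sh4}
\|z[t,g,v^\sharp(t)]-z[t',g,v^\sharp(t')]\|_{H^{-1}}\lesssim|t-t'|\,\gamma D .
\end{equation}
\end{lemma}
\begin{proof}
See Appendix \ref{app:shift}.
\end{proof}

\subsection{Induction hypothesis}

Let $L$ be the constant chosen in Lemma \ref{lem:geo} below, and put
\[
g^n=\mathcal Te^n+Lh\,\nu(t_n),\qquad\tilde X^n=Y(t_n)+g^n,\qquad\gamma_n=\sqrt h+\|e^n\|_{H^1}.
\]
Let $Z^n$ be the shift of $U(t_n)$ by $g^n$. With $Z^{-1}=Z^0$ and $\gamma_{-1}=\gamma_0$, define
\[
w^{n+1}=u^{n+1}-\Pi Z^n\in V_h,\qquad n\ge-1 .
\]
Since $e^0=0$, we have $\|w^0\|\lesssim h$, and hence $\|w^0\|_1\lesssim1$. We assume that
\begin{equation}\label{eq:ind}
\|w^n\|^2+\|e^n\|_{H^1}^2\le Ah\qquad\text{for }0\le n\le l,
\end{equation}
where $A\ge1$ is determined in Section \ref{sec:energy}. Until then, hidden constants are independent of $A$ and $c_1$, while $h$ is small depending on $A$. We write $o(1)$ for quantities that tend to zero with $h$ when $A$ is fixed. We fix $\mu$ so that $g^n$ is small under \eqref{eq:ind}. Note that $\|g^n\|_{H^1}\lesssim\gamma_n$.

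\subsection{Geometric relations}

At level $n\le l$, call a simplex \emph{good} if $|\nabla_ke^n|\le1$ on it and $e^n=\mathcal Te^n$ at one of its points. Let $M_g$ be the union of the good simplices and $M_b=M\setminus M_g$. By Lemma \ref{lem:trunc},
\begin{equation}\label{eq:bad}
|M_b|+\|\nabla_kX^n\|_{L^2(M_b)}^2\lesssim\|e^n\|_{H^1}^2,\qquad|X^n-\tilde X^n|\lesssim h\quad\text{on }M_g .
\end{equation}

\begin{lemma}\label{lem:geo}
Let $L$ be sufficiently large. If $v$ is admissible at $t_n$ and $\tilde v$ is its shift by $g^n$, then
\begin{equation}\label{eq:layer}
J^n\Pi\tilde v=J^n\Pi v^\flat\quad\text{on }M_g .
\end{equation}
Every grid function satisfies
\begin{gather}
\|R\phi\circ\tilde X^n\|_{L^4(M)}+h^{d/6}\|\phi\|_{L^\infty}\lesssim\|\phi\|_1,\label{eq:t1}\\
\|J^n\phi-R\phi\circ\tilde X^n\|_{L^2(M_g)}+h\|\nabla J^n\phi\|_{L^2(M_g)}\lesssim\sqrt h\,\|\phi\|_1,\label{eq:t2}\\
\|J^n\phi\|_{L^{3/2}}\lesssim\|\phi\|_1,\qquad\|J^n\phi\|_{L^2}^2+h^{d-1}\|\nabla J^n\phi\|_{L^2}^2\lesssim A\|\phi\|_1^2.\label{eq:t3}
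\end{gather}
Finally,
\begin{equation}\label{eq:de}
\delta e^n=\tau(J^nw^{n+1}+\rho^n),\qquad\|\rho^n\|_{H^1}\lesssim\gamma_n,\qquad\|\rho^n\|_{L^\infty}\lesssim1,
\end{equation}
and $\rho^n=Z^n\circ\tilde X^n-(U\circ Y)(t_n)+O(h)$ on $M_g$.
\end{lemma}

\begin{proof}
The ball of radius $Lh$ about $Y(s)-Lh\nu(s)$ lies in $\Omega^-$. Since $\|\nabla\xi\|_{L^\infty}\le\frac14$, its image under $\Phi$ contains the ball of radius $Lh/2$ about $(Y+\mathcal Te^n)(s)$. If $s$ lies in a good simplex, then the markers of that simplex lie within $Ch$ of this point, with $C$ independent of $L$. The locality of $J\Pi$ gives \eqref{eq:layer}.

Estimate \eqref{eq:t1} follows from the trace theorem for $R\phi\circ\Phi$ and from $H^1(\T)\subset L^6(\T)$. On $M_g$, the two functions in \eqref{eq:t2} are bounded by $Ch\,\mathsf D\phi\circ\tilde X^n$. Since $\tilde X^n$ is uniformly bi-Lipschitz,
\begin{equation}\label{eq:Dtrace}
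\|\mathsf D\phi\circ\tilde X^n\|_{L^2(M)}^2\lesssim h^{-1}\|\nabla_h\phi\|^2,
\end{equation}
which proves \eqref{eq:t2}. On $M_b$ we have $|J^n\phi|\lesssim h^{-1/2}\|\phi\|_1$ and $|\nabla J^n\phi|\lesssim h^{-d/2}\|\phi\|_1|\nabla_kX^n|$. With \eqref{eq:bad} and $A^{2/3}h^{1/6}\le1$, this gives \eqref{eq:t3}.

By \eqref{eq:s2}, $\rho^n=J^n\Pi Z^n-\delta Y^n/\tau$. As $J\Pi Z^n$ is uniformly Lipschitz, $|\rho^n|\lesssim1$ and $|\nabla\rho^n|\lesssim1+|\nabla e^n|$ everywhere. This suffices on $M_b$. On $M_g$ use \eqref{eq:layer}, together with $\|J\Pi U^\flat-U^\flat\|_{W^{1,\infty}}\lesssim h$ and $\partial_tY=U^\flat\circ Y$. We obtain $\rho^n=I_k(U^\flat\circ X^n-U^\flat\circ Y^n)+O(h)$ in $W^{1,\infty}(M_g)$. Hence $|\rho^n|+|\nabla\rho^n|\lesssim h+|e^n|+|\nabla e^n|$ there. The last claim follows from \eqref{eq:bad} and $Z^n\circ\tilde X^n=U^\flat\circ\tilde X^n$.
\end{proof}

\section{Stability estimates}\label{sec:stab}

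\subsection{Consistency error}

For $\phi\in V_h$ define
\[
d^n(\phi)=\ell^n(J^n\phi)-\Big(\Pi\frac{Z^n-Z^{n-1}}\tau,\phi\Big)_h-b_h(\Pi Z^{n-1},\Pi Z^{n-1+\vartheta},\phi)-(\nabla_h\Pi Z^n,\nabla_h\phi)_h .
\]
Put $\iota_0=1$, and $\iota_n=\|w^n\|_1$ for $n\ge1$.

\begin{lemma}\label{lem:cons}
For $n\le l$,
\[
\Big|d^n(\phi)-\int_{M_b}F_k^n\cdot J^n\phi\Big|\lesssim(\gamma_n+\gamma_{n-1})\|\phi\|_1+\iota_n\|\phi\|^{1/2}\|\phi\|_1^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $v=R\phi$. Write $\approx$ for equality up to the stated bound, and evaluate exact quantities at $t_n$. For $n\ge1$,
\begin{multline}\label{eq:Zdiff}
Z^n-Z^{n-1}=\big(U(t_n)-U(t_{n-1})\big)+\big(z[t_n,g^n,U^\sharp]-z[t_n,g^{n-1},U^\sharp]\big)\\
+\big(z[t_n,g^{n-1},U^\sharp]-z[t_{n-1},g^{n-1},U^\sharp(t_{n-1})]\big).
\end{multline}
By Lemma \ref{lem:trunc}, \eqref{eq:de} and \eqref{eq:t3}, we have $\|g^n-g^{n-1}\|_{L^{3/2}}\lesssim\tau(\|w^n\|_1+\gamma_{n-1})$. Also $\|\Pi^*\phi\|_{L^3}\lesssim\|\phi\|^{1/2}\|\phi\|_1^{1/2}$. So \eqref{eq:Utime}, \eqref{eq:sh3}, \eqref{eq:sh4} and \eqref{eq:local} give
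\[
\tau^{-1}(Z^n-Z^{n-1},\Pi^*\phi)\approx(\partial_tU,v).
\]
For $n=0$ this holds trivially, because $\iota_0=1$.

The fields $Z^{n-1},Z^n$ are bounded and lie within $C(\gamma_n+\gamma_{n-1})$ of $U$ in $L^2$. By \eqref{eq:g4}, the convection term is therefore $\approx(U\cdot\nabla U,v)$. By \eqref{eq:g1} and \eqref{eq:sh1}, the viscous term is $\approx(\nabla Z^n,\nabla v)$.

Now change variables by $\Phi$. By \eqref{eq:sh1} and \eqref{eq:ext}, $(\nabla Z^n,\nabla v)\approx(\nabla U,\nabla(v\circ\Phi))$. Since $\dv v=0$, we have $|\dv(v\circ\Phi)|\lesssim|\nabla\xi||\nabla v\circ\Phi|$. Testing \eqref{eq:weak} with $v\circ\Phi$ and using \eqref{eq:comp} therefore gives
\[
d^n(\phi)\approx\int_MF_k^n\cdot J^n\phi-\int_MF\cdot v\circ\tilde X^n .
\]
By \eqref{eq:Dtrace}, the interpolant $\psi=I_k(v\circ\tilde X^n)$ satisfies $\|\psi-v\circ\tilde X^n\|_{L^2}+h\|\nabla\psi\|_{L^2}\lesssim\sqrt h\|\phi\|_1$. So \eqref{eq:ell} allows us to replace $F$ by $F_k^n$. We conclude with \eqref{eq:t2} on $M_g$, and with \eqref{eq:t1} and \eqref{eq:bad} for the integral of $v\circ\tilde X^n$ over $M_b$.
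\end{proof}

\subsection{Refined estimate on the exceptional set}

For $d=3$, the direct bound for the remaining term is $Ah\cdot h^{-1/2}\|\phi\|_1$. It has the right order but depends on $A$, so it would close the induction only for short times. The next lemma shows that the excess is a time difference.

\begin{lemma}\label{lem:bad}
There are numbers $\mathcal G^n$, $0\le n\le l+1$, with $|\mathcal G^n|\lesssim h^{1/4}\|e^n\|_{H^1}^2$, such that for $n\le l$
\[
\Big|\int_{M_b}F_k^n\cdot J^nw^{n+1}-\frac{\delta\mathcal G^n}\tau\Big|\lesssim\sqrt h\,\|w^{n+1}\|_1+\gamma_n^2+o(1)\|w^{n+1}\|_1^2 .
\]
\end{lemma}
\begin{proof}
See Appendix \ref{app:bad}.
\end{proof}

\subsection{Energy estimate}\label{sec:energy}

\begin{proposition}\label{prop:energy}
Under the hypotheses of Theorem \ref{thm:main},
\[
\max_n\big(\|w^n\|^2+\|e^n\|_{H^1}^2\big)+\sum_n\big(\tau\|w^{n+1}\|_1^2+\|\delta w^n\|^2\big)\le Ch .
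\]
\end{proposition}

\begin{proof}
Assume \eqref{eq:ind}, let $n\le l$, and write $w=w^{n+1}$. Testing \eqref{eq:s1} with $w$ gives
\begin{equation}\label{eq:erreq}
\tfrac12\delta\|w^n\|^2+\tfrac12\|\delta w^n\|^2+\tau\|\nabla_hw\|^2+\tau\mathcal I+\tau\mathcal C=\tau d^n(w),
\end{equation}
where
\begin{align*}
\mathcal I&=\int_{M_k}\big(\Sigma^n-\sigma(\nabla_kY^n)\big):\nabla_kJ^nw,\\
\mathcal C&=b_h(u^n,u^{n+\vartheta},w)-b_h(\Pi Z^{n-1},\Pi Z^{n-1+\vartheta},w).
\end{align*}

Since the $Z^n$ are bounded, $\mathcal C=b_h(w^n,w^{n+\vartheta},w)+O((\|w^n\|+\|w\|)\|w\|_1)$. The first term vanishes if $\vartheta=1$. If $\vartheta=0$, it equals $-b_h(w^n,\delta w^n,w)$. Because $\|w^n\|_{L^\infty}^2\le Ah^{1-d}$, its contribution to \eqref{eq:erreq} is then at most $\frac14\|\delta w^n\|^2+CA\tau^2h^{1-d}\|w\|_1^2$ in absolute value.

Let $\mathcal H^n=\int_{M_k}W(\nabla_kX^n|\nabla_kY^n)$, which is comparable to $\|\nabla e^n\|_{L^2}^2$. Put $\sigma_Y^n=\sigma(\nabla_kY^n)$ and $\varsigma=\sigma(\nabla_kX^n)-\sigma_Y^n$. Apply the upper bound in (A2) to the increment of $X$ and the lower bound to the increment of $Y$. This gives
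\[
\delta\mathcal H^n\le\int_{M_k}\varsigma:\nabla_k\delta e^n+\big(\varsigma:\nabla_k\delta Y^n-\delta\sigma_Y^n:\nabla_ke^n\big)-\delta\sigma^n_Y:\nabla_k\delta e^n+\tfrac\Lambda2|\nabla_k\delta X^n|^2 .
\]
By \eqref{eq:sigma} and the symmetry of $D^2W$, the bracket is $O(\tau|\nabla e^n|^2+\tau^2|\nabla e^n|)$. By \eqref{eq:de}, both $\nabla_k\delta X^n$ and $\nabla_k\delta e^n$ equal $\tau\nabla_kJ^nw+O(\tau)$ in $L^2$. Let $\mathcal S=\tau^2\int_{M_k}|\nabla_kJ^nw|^2$. Young's inequality and $\tau\lesssim h$ give
\begin{gather*}
\delta\mathcal H^n\le\tau\int_{M_k}\varsigma:\nabla_kJ^nw+\tfrac34\Lambda\mathcal S+C\tau\gamma_n^2,\\
\tau\int_{M_k}\nabla_k\delta X^n:\nabla_kJ^nw\ge\tfrac34\mathcal S-C\tau^2 .
\end{gather*}
With \eqref{eq:t3}, it follows that
\[
\delta\mathcal H^n\le\tau\mathcal I+C\tau\gamma_n^2+C(1-\vartheta)A\tau^2h^{1-d}\|w\|_1^2 .
\]
From \eqref{eq:de}, \eqref{eq:t3} and $H^1(M)\subset L^3(M)$ we also have
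\[
\delta\|e^n\|_{L^2}^2\lesssim\tau\gamma_n\|w\|_1+\tau\gamma_n^2+o(1)\tau\|w\|_1^2 .
\]

Put $\mathcal F^n=\frac12\|w^n\|^2+\mathcal H^n+\|e^n\|_{L^2}^2-\mathcal G^n$. For $n\le l+1$ this is comparable to $\|w^n\|^2+\|e^n\|_{H^1}^2$. Choose $c_1$ with $Ac_1$ sufficiently small. Adding the estimates above and using Lemmas \ref{lem:cons} and \ref{lem:bad}, we obtain
\[
\delta\mathcal F^n+\tfrac14\|\delta w^n\|^2+\tfrac\tau2\|w^{n+1}\|_1^2\le\tfrac\tau4\iota_n^2+C\tau\big(h+\mathcal F^{n-1}+\mathcal F^n+\mathcal F^{n+1}\big),
\]
with $\mathcal F^{-1}=0$. Sum over $n\le l$. The terms $\iota_n^2$ with $n\ge1$ are absorbed on the left, and $\tau\iota_0^2\lesssim h$. Gr\"onwall's inequality gives the asserted bound up to level $l+1$, with a constant $C_*$ independent of $A$, $c_1$ and $l$.

We take $A=\max(1,C_*)$, and then fix $c_1$ and $h_0$. This closes the induction. Any fixed $p$ may be used in this section, so $c_1$ and $h_0$ do not depend on $a,b,\alpha$.
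\end{proof}

From now on $A$ is absorbed in the constants. Thus $\gamma_n\lesssim\sqrt h$ and $|M_b|\lesssim h$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Define $q$ by $1/q=1-d/(p(d-1))$, and put $\alpha_p=d/2-d/p$. As $p\downarrow d$, the numbers $p'$, $q$ and $\alpha_p$ tend to the three limits in the theorem. It therefore suffices to prove \eqref{eq:main} with $(a,b,\alpha)=(p',q,\alpha_p)$.

\subsection{The adjoint problem}

For $\eta:M\to\R^d$, let $(v,\pi)=(S(t)\eta,S^\pi(t)\eta)$ solve $\dv v=0$, $\int\pi=0$ and
\[
(\nabla v,\nabla\psi)+(v,\psi)-(\pi,\dv\psi)=\int_M\eta\cdot\psi\circ Y(t)\qquad\text{for all }\psi .
\]
We use the following standard facts about single layer potentials \cite{HsW,Grubb}. The pair $(S,S^\pi)$ is bounded from $W^{1-1/p,p}(M)$ to $W^{2,p}(\Omega^\pm)\times W^{1,p}(\Omega^\pm)$, and $S$ is bounded from $W^{-1/p,p}(M)$ to $W^{1,p}(\T)$. The map $S_\Gamma\eta=(S\eta)\circ Y$ is a classical pseudodifferential operator of order $-1$. The one-sided traces of $\nabla S\eta$ and $S^\pi\eta$ are classical operators of order $0$. These operators on $M$ depend smoothly on $t$.

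The pull-back of $S(t)\eta$ by $\Psi_t$ solves a Stokes system with a fixed right-hand side and with coefficients smooth in $t$. So it is smooth in $t$ with values in $W^{1,p}$. Hence $\mathcal K(t)=S(t)-E_tS(t)$ satisfies
\begin{equation}\label{eq:K}
\|\mathcal K\eta\|_{W^{1,p}}+\|\mathcal K'\eta\|_{L^p}\lesssim\|\eta\|_{W^{-1/p,p}} .
\end{equation}

We consider pairs of the form
\begin{equation}\label{eq:form}
v=S\eta+v_0,\qquad\pi=S^\pi\eta+\pi_0,\qquad v_0\in W^{2,p}(\T),\quad\dv v_0=0,\quad\pi_0\in W^{1,p}(\T).
\end{equation}
For $\eta\in W^{1-1/p,p}(M)$, such a $v$ is admissible with $v^\sharp=\mathcal K\eta$. Let $G_*=\Delta v-\nabla\pi$, computed separately in $\Omega^\pm$. Then
\begin{equation}\label{eq:weakdual}
(\nabla v,\nabla\psi)-(\pi,\dv\psi)+(G_*,\psi)=\int_M\eta\cdot\psi\circ Y .
\end{equation}
Define the tensor
\[
\mathsf E=(\nabla U:\nabla v)I-\nabla U^\top\nabla v-\nabla v^\top\nabla U+P\nabla v^\top+\pi\nabla U^\top ,
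\]
and define $\mathcal N$ on $M$ by $\int_M\mathcal N\cdot\psi\circ Y=-\int_\Gamma[\mathsf E]\nu\cdot\psi$. Since $U$ and $v$ are divergence free, $\dv\mathsf E=-\nabla v^\top G-\nabla U^\top G_*$ in $\Omega^\pm$. So, for Lipschitz $\xi$,
\begin{equation}\label{eq:EM}
\int_\T\mathsf E:\nabla\xi=(G,\nabla v\,\xi)+(G_*,\nabla U\,\xi)+\int_M\mathcal N\cdot\xi\circ Y .
\end{equation}
The vector $\nabla U^\top\nu$ does not jump, because $[\nabla U]=[\partial_\nu U]\otimes\nu$ has zero trace. Thus $\pi_0$ does not enter $\mathcal N$. It follows that $\mathcal N$ is the sum of an operator of order $0$ applied to $\eta$ and a smooth multiplier applied to $\nabla v_0\circ Y$.

Let $\mathsf C=D^2W(\nabla Y)$ and $\langle\mathcal L\psi,\psi'\rangle=\int_M\mathsf C\nabla\psi:\nabla\psi'$. For a final time $t_l\le T$, the adjoint problem is
\begin{equation}\label{eq:dual}
\begin{aligned}
-\partial_tv-U\cdot\nabla v-\nabla v^\top U-G_*&=f_*&&\text{in }\Omega^\pm(t),&\qquad v(t_l)&=0,\\
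-\partial_t\eta+\mathcal L(v\circ Y)+\mathcal N&=g_*&&\text{on }M,&\eta(t_l)&=\psi_* .
\end{aligned}
\end{equation}
Let $L^p_{\rm div}$ be the space of divergence-free $L^p$ fields, and put
\[
\mathbb E_0=L^p_{\rm div}\times W^{-1/p,p}(M),\qquad\mathbb E_1=(W^{2,p}\cap L^p_{\rm div})\times W^{1-1/p,p}(M).
\]

\begin{lemma}\label{lem:dual}
Let $f_*$, $g_*$ and $\psi_*$ have norm at most one in $L^2(0,t_l;L^p(\T))$, $L^2(0,t_l;L^{q'}(M))$ and $H^{\alpha_p}(M)$, respectively. Then \eqref{eq:dual} has a solution of the form \eqref{eq:form}. The function
\[
D(t)=\|(v_0,\eta)\|_{\mathbb E_1}+\|\partial_t(v_0,\eta)\|_{\mathbb E_0}+\|\pi_0\|_{W^{1,p}}
\]
satisfies $\|D\|_{L^2(0,t_l)}+\sup_t\|(v_0,\eta)\|_{\mathbb E_0}\lesssim1$, uniformly in $l$.
\end{lemma}
\begin{proof}
See Appendix \ref{app:dual}.
\end{proof}

We take data with constant values $f_*^n,g_*^n$ on $(t_n,t_{n+1})$. Let $\eta^n,v_0^n,\pi_0^n$ be the means over this interval, and let $D_n^2$ be the mean of $D^2$. Build $v^n,\pi^n,G_*^n,\mathcal N^n$ from these means by the formulas above at time $t_n$. Then $\tau\sum_nD_n^2\lesssim1$ and
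\begin{equation}\label{eq:Dn}
\tn{v^n}+\|G_*^n\|_{L^p}+\|\pi^n\|_{L^\infty}+\|\eta^n\|_{L^\infty}+\|\mathcal N^n\|_{L^\infty}\lesssim D_n .
\end{equation}
Mollification at scale $\tau$ shows that $\|\psi\circ Y(t)-\psi\circ Y(t_n)\|_{L^2}\lesssim\sqrt\tau\|\psi\|_{H^1(\T)}$ for $|t-t_n|\le\tau$. Consequently $\|(S(t)-S(t_n))\eta\|_{H^1}\lesssim\sqrt\tau\|\eta\|_{L^2}$. Note also that $G_*=S\eta+\Delta v_0-\nabla\pi_0$. Averaging \eqref{eq:dual} thus gives, with $U$, $Y$ and $\mathcal L$ taken at $t_n$,
\begin{equation}\label{eq:avg}
\begin{aligned}
-U\cdot\nabla v^n-(\nabla v^n)^\top U-G_*^n&=f_*^n+\frac{v(t_{n+1})-v(t_n)}\tau+O(\sqrt\tau D_n)&&\text{in }L^2(\T),\\
\mathcal L(v^n\circ Y)+\mathcal N^n&=g_*^n+\frac{\eta(t_{n+1})-\eta(t_n)}\tau+O(\sqrt\tau D_n)&&\text{in }H^{-1}(M).
\end{aligned}
\end{equation}

\subsection{Linearization of one time step}

Let $\eps^n=\Pi^*u^n-U(t_n)$. With $e^{-1}=0$, define
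\[
\beta_n=\sqrt h+\|w^n\|_1+\|w^{n+1}\|_1+\tau^{-1/2}\|\delta w^n\|+\|e^{n-1}\|_{L^q}^{1/2}+\|e^n\|_{L^q}^{1/2}.
\]
By Proposition \ref{prop:energy},
\begin{equation}\label{eq:beta}
\tau\sum_{n<l}\beta_n^2\lesssim h+\tau\sum_{n<l}\|e^n\|_{L^q}.
\end{equation}
Lemma \ref{lem:trunc} gives $\|g^n\|_{L^q}\lesssim h+\|e^n\|_{L^q}$. From this, \eqref{eq:de} and \eqref{eq:t3},
\begin{equation}\label{eq:small1}
\|g^n\|_{L^q}^{1/2}+\|\delta e^n\|_{H^1}\lesssim\beta_n,\qquad\|\delta e^n\|_{L^2}+\|g^n-g^{n-1}\|_{L^2}\lesssim\tau\beta_n ,
\end{equation}
where $g^{-1}=g^0$. We also have
\begin{equation}\label{eq:small2}
\|\eps^0\|\lesssim h,\qquad\|\eps^n\|\lesssim\sqrt h,\qquad\|\eps^{n+1}\|_{H^1}\lesssim\beta_n,\qquad\|\delta\eps^n\|\lesssim\sqrt\tau\beta_n .
\end{equation}
The first bound follows from the choice of $u^0$. For the next two, write
\begin{equation}\label{eq:split}
\eps^{n+1}=\Pi^*w^{n+1}+(\Pi^*\Pi Z^n-Z^n)+(Z^n-U(t_n))+(U(t_n)-U(t_{n+1})),
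\end{equation}
and use \eqref{eq:local}, \eqref{eq:g3}, \eqref{eq:sh1}, \eqref{eq:sh2} and \eqref{eq:Utime}. For the last bound use \eqref{eq:Zdiff}. Its first two brackets are $O(\tau+\tau\beta_n)$ in $L^2$. The third is $O(\tau\sqrt h)$ in $H^{-1}$ and $O(\beta_n)$ in $H^1$, hence $O(\sqrt\tau\beta_n)$ in $L^2$.

Let $\tilde v^n=v^n+z^n$ be the shift of $v^n$ by $g^n$. The next lemma is the core of the proof.

\begin{lemma}\label{lem:step}
For $0\le n<l$, with $U$, $Y$ and $\mathcal L$ taken at $t_n$,
\begin{multline*}
\Big(\frac{\delta\eps^n}\tau,\tilde v^n\Big)-\big(\eps^{n+1},U\cdot\nabla v^n+(\nabla v^n)^\top U+G_*^n\big)\\
+\int_M\eta^n\cdot\frac{\delta e^n}\tau+\big\langle\mathcal L(v^n\circ Y)+\mathcal N^n,e^n\big\rangle=O(\sqrt h\,\beta_nD_n).
\end{multline*}
\end{lemma}

\begin{proof}
We drop the index $n$, put $\eps=\eps^{n+1}$ and $w=w^{n+1}$, and write $\approx$ for equality up to $O(\sqrt h\beta D)$. We test \eqref{eq:s1} with $\phi=\Pi\tilde v\in V_h$ and treat its terms in turn.

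\emph{Step 1: inertia.} By \eqref{eq:Utime} with $a=1$,
\[
\tau^{-1}(\delta u^n,\phi)_h\approx\tau^{-1}(\delta\eps^n,\tilde v)+(\partial_tU,\tilde v).
\]
By \eqref{eq:g5} and \eqref{eq:small2}, the convection term is $\approx-((U+\eps)\otimes(U+\eps),\nabla\tilde v)$. The part quadratic in $\eps$ is $O(hD)$. In the linear part we may replace $\nabla\tilde v$ by $\nabla v$, because $\|\nabla z\|\lesssim\beta D$ by \eqref{eq:sh2}. Therefore
\begin{equation}\label{eq:step1}
\Big(\frac{\delta u^n}\tau,\phi\Big)_h+b_h(u^n,u^{n+\vartheta},\phi)\approx\Big(\frac{\delta\eps^n}\tau,\tilde v\Big)+(G,\tilde v)-(\eps,U\cdot\nabla v+\nabla v^\top U).
\end{equation}

\emph{Step 2: viscosity.} Let $u=Z^n+Rw$, which is divergence free. Both $\omega(\nabla Z^n)$ and $\omega(\nabla\tilde v)/D$ are $O(\sqrt h)$. So \eqref{eq:g1} and \eqref{eq:g2} give
\[
(\nabla_hu^{n+1},\nabla_h\phi)_h\approx(\nabla u,\nabla\tilde v).
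\]
Put $\zeta=u\circ\Phi-U$ and $\hat v=\tilde v\circ\Phi$. By Lemma \ref{lem:shift},
\[
\|\zeta\|_{H^1}+\|\nabla(u-U)\|\lesssim\beta,\qquad\|\hat v-v\|_{H^1}\lesssim\sqrt hD,\qquad\|\nabla\hat v\|_{L^\infty}\lesssim D,\qquad\|\nabla\xi\|\lesssim\sqrt h .
\]
We have $\det\nabla\Phi\,(\nabla\Phi)^{-1}(\nabla\Phi)^{-\top}=I+\mathsf B+O(|\nabla\xi|^2)$, with $\mathsf B=(\dv\xi)I-\nabla\xi-\nabla\xi^\top$. Changing variables and discarding products of two small factors gives
\[
(\nabla u,\nabla\tilde v)\approx(\nabla U,\nabla\hat v)+(\nabla\zeta,\nabla v)+(\nabla U\,\mathsf B,\nabla v).
\]
If $f$ is divergence free and $\hat f=f\circ\Phi$, then $\dv\hat f=\nabla\hat f^\top:\nabla\xi+O(|\nabla\hat f||\nabla\xi|^2)$. Taking $f=\tilde v$ and $f=u$, we get
\[
(P,\dv\hat v)\approx(P\nabla v^\top,\nabla\xi),\qquad(\pi,\dv\zeta)\approx(\pi\nabla U^\top,\nabla\xi).
\]
Test \eqref{eq:weak} with $\hat v$ and \eqref{eq:weakdual} with $\zeta$. The terms containing $\nabla\xi$ add up to $\int\mathsf E:\nabla\xi$. By \eqref{eq:EM},
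\[
(\nabla u,\nabla\tilde v)\approx-(G,\hat v-\nabla v\,\xi)-(G_*,\zeta-\nabla U\xi)+\int_M\big(F\cdot\tilde v\circ\tilde X+\eta\cdot\zeta\circ Y+\mathcal N\cdot g\big).
\]

We simplify the terms on the right. First,
\begin{align*}
\hat v-\nabla v\,\xi-\tilde v&=\int_0^1(\nabla\tilde v\circ\Phi_\theta-\nabla v)\xi\,d\theta,\\
\zeta-\nabla U\xi-(u-U)&=\int_0^1(\nabla u\circ\Phi_\theta-\nabla U)\xi\,d\theta .
\end{align*}
By \eqref{eq:sh2} and $\|\xi\|_{L^{p^*}}\lesssim\sqrt h$, the $L^{p'}$ norms of these expressions are $O(\sqrt h\beta D)$ and $O(\sqrt h\beta)$. Moreover, $\|u-U-\eps\|\lesssim h(1+\|w\|_1)$ by \eqref{eq:local}.

Second, $\zeta\circ Y=Z^n\circ\tilde X-U\circ Y+Rw\circ\tilde X$. By Lemma \ref{lem:geo}, this differs from $\delta e^n/\tau$ by $O(\sqrt h\beta)$ in $L^2(M_g)$. On $M_b$ both functions are $O(1+h^{-1/2}\|w\|_1)$, and $|M_b|\lesssim h$. So the difference is $O(\sqrt h\beta)$ in $L^1(M)$.

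Third, $\|g-e\|_{L^1}\lesssim h+|\{\mathcal Te\ne e\}|^{1/2}\|e\|_{L^2}\lesssim h$. With \eqref{eq:Dn} we arrive at
\begin{equation}\label{eq:step2}
(\nabla_hu^{n+1},\nabla_h\phi)_h\approx-(G,\tilde v)-(G_*,\eps)+\int_M\Big(F\cdot\tilde v\circ\tilde X+\eta\cdot\frac{\delta e^n}\tau+\mathcal N\cdot e\Big).
\end{equation}

\emph{Step 3: elasticity.} Let $\psi=J^n\phi$. Since $J\phi$ is bounded by $CD$ in $W^{1,\infty}$, we have $|\psi|\lesssim D$ and $|\nabla\psi|\lesssim D(1+|\nabla e|)$. On $M_g$ we have $|\psi-\tilde v\circ\tilde X|\lesssim hD$. Hence \eqref{eq:ell} and \eqref{eq:bad} give
\[
\ell^n(\psi)\approx\int_MF\cdot\tilde v\circ\tilde X .
\]
The part of $\Sigma^n$ containing $\vartheta$ is negligible. Indeed, $\|\nabla\delta X^n\|_{L^1(M_g)}\lesssim\tau(1+h^{-1/2}\|w\|_1)$ by \eqref{eq:t2}. On $M_b$ we use $\|\nabla\delta X^n\|_{L^2}\lesssim\beta$ and $\|\nabla\psi\|_{L^2(M_b)}\lesssim\sqrt hD$. By \eqref{eq:sigma} and \eqref{eq:bad}, we therefore have
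\[
\int_{M_k}\Sigma^n:\nabla_k\psi\approx-\int_MF\cdot\tilde v\circ\tilde X+\int_{M_g}\mathsf C\nabla e:\nabla\psi .
\]
We claim that
\begin{equation}\label{eq:claim}
\|\nabla\psi-\nabla(v\circ Y)\|_{L^2(M_g)}\lesssim\beta D .
\end{equation}
Since $\|\nabla e\|_{L^2}\lesssim\sqrt h$ and $\int_{M_b}|\nabla e|\lesssim h$, the claim implies
\begin{equation}\label{eq:step3}
\int_{M_k}\Sigma^n:\nabla_k\psi\approx-\int_MF\cdot\tilde v\circ\tilde X+\langle\mathcal L(v\circ Y),e\rangle .
\end{equation}
The sum of \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} is the assertion of the lemma.

\emph{Step 4: proof of \eqref{eq:claim}.} Let
\[
\mathfrak m(s)^p=\sup_{0<\varrho<1/2}\varrho^{1-d}\int_{B(Y(s),\varrho)}|\nabla^2v^\flat|^p .
\]
Vitali's covering lemma gives $|\{\mathfrak m>\lambda\}|\lesssim(D/\lambda)^p$. So $\|\mathfrak m\|_{L^{p_1}}\lesssim D$ for every $p_1<p$. By Morrey's inequality, the oscillation of $\nabla v^\flat$ on $B(Y(s),\varrho)$ is at most $C\varrho^{1-1/p}\mathfrak m(s)$.

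For $s\in M_g$, \eqref{eq:layer} gives $\psi=J^n\Pi v^\flat$ on the simplex containing $s$. There $\psi$ depends only on the values of $v^\flat$ in $B(Y(s),|g(s)|+Ch)$. Subtract from $v^\flat$ its affine Taylor polynomial at $Y(s)$, which $J\Pi$ reproduces. This yields
\[
|\nabla\psi-\nabla(v\circ Y)|\lesssim(|g|+h)^{1-1/p}\mathfrak m+(|\nabla e|+h)D\qquad\text{on }M_g .
\]
By H\"older's inequality, the left side of \eqref{eq:claim} is at most $CD(\sqrt h+\|g\|_{L^c}^{1-1/p})$ for any $c>c_p:=2(p-1)/(p-2)$.

Let $\theta=1/(p-1)$, so that $1/c_p=(1-\theta)/2$. The inequality
\[
\frac1{c_p}>\frac\theta q+(1-\theta)\Big(\frac12-\frac1{d-1}\Big)
\]
is equivalent to $(p-1)(p-d)>0$, and so it holds. For $c$ close to $c_p$, the Gagliardo--Nirenberg inequality therefore gives $\|g\|_{L^c}\lesssim\|g\|_{L^q}^\theta\|g\|_{H^1}^{1-\theta}$. Thus
\[
\|g\|_{L^c}^{1-1/p}\lesssim\big(\|g\|_{L^q}^{1/2}\big)^{2/p}(\sqrt h)^{1-2/p}\lesssim\beta .\qedhere
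\]
\end{proof}

\subsection{First-order error estimates}

Insert \eqref{eq:avg} into Lemma \ref{lem:step} and multiply by $\tau$. The remainders in \eqref{eq:avg} are paired with $\eps^{n+1}$ and $e^n$, which are $O(\sqrt h)$ in $L^2$ and $H^1$, respectively.

Next replace $v^n$ by $v(t_n)$, and $\eta^n$ by $\eta(t_{n+1})$, in the terms containing $\delta\eps^n$ and $\delta e^n$. These changes are $O(\tau D_n)$ in $L^2(\T)$ and in $W^{-1/p,p}(M)\subset H^{-1/2}(M)$, respectively. By \eqref{eq:small1} and \eqref{eq:small2}, $\|\delta\eps^n\|+\|\delta e^n\|_{H^{1/2}}\lesssim\sqrt\tau\beta_n$. We obtain
\[
\delta\Big((\eps^n,v(t_n))+\langle\eta(t_n),e^n\rangle\Big)+(\delta\eps^n,z^n)+\tau(\eps^{n+1},f_*^n)+\tau\int_Mg_*^n\cdot e^n=O(\tau\sqrt h\,\beta_nD_n).
\]
On summation over $n<l$, the first term gives $\int_M\psi_*\cdot e^l-(\eps^0,v(0))$, and $(\eps^0,v(0))=O(h)$. The second term gives
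\[
(\eps^l,z^{l-1})-(\eps^0,z^0)-\sum_{n=1}^{l-1}(\eps^n,z^n-z^{n-1}).
\]
The two boundary terms are $O(h)$, since $\|z^n\|\lesssim\sqrt h$ by \eqref{eq:sh1}, \eqref{eq:K} and Lemma \ref{lem:dual}.

Recall that $z^n=z[t_n,g^n,\mathcal K(t_n)\eta^n]$. To pass from $z^n$ to $z^{n-1}$, change first $\eta$, then $g$, and then $t$.
\begin{itemize}
\item The first change is $O(\tau\sqrt h(D_n+D_{n-1}))$ in $L^2$, by \eqref{eq:sh1} and \eqref{eq:K}.
\item The second is $O(\tau\beta_nD_{n-1})$ in $L^2$, by \eqref{eq:sh3} and \eqref{eq:small1}.
\item The third is $O(\tau\sqrt hD_{n-1})$ in $H^{-1}$, by \eqref{eq:sh4} and \eqref{eq:K}.
\end{itemize}
With \eqref{eq:small2}, this gives $|(\eps^n,z^n-z^{n-1})|\lesssim\tau\sqrt h(\beta_n+\beta_{n-1})(D_n+D_{n-1})$.

Now use the Cauchy--Schwarz inequality in $n$ and \eqref{eq:beta}, and take the supremum over the data. The quantity
\[
\mathfrak E=\Big(\tau\sum_{n<l}\|\eps^{n+1}\|_{L^{p'}}^2\Big)^{1/2}+\Big(\tau\sum_{n<l}\|e^n\|_{L^q}^2\Big)^{1/2}+\|e^l\|_{H^{-\alpha_p}}
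\]
then satisfies
\[
\mathfrak E\lesssim\sqrt h\,(h+\mathfrak E)^{1/2}.
\]
Hence $\mathfrak E\lesssim h$, uniformly in $l$. Furthermore, $\tau\|e^l\|_{L^q}^2\lesssim h^2$, $\|Y^n-Y(t_n)\|_{H^1}\lesssim k$, and $\|Ju^n-\Pi^*u^n\|\lesssim h(1+\|w^n\|_1)$. This proves \eqref{eq:main}.

Returning to \eqref{eq:beta}, we find $\tau\sum_n\beta_n^2\lesssim h$. The decomposition \eqref{eq:split}, with $J$ in place of $\Pi^*$, gives
\[
\|Ju^{n+1}-U(t_{n+1})\|\lesssim\sqrt h,\qquad\|\nabla(Ju^{n+1}-U(t_{n+1}))\|\lesssim\beta_n .
\]
With Proposition \ref{prop:energy}, this proves \eqref{eq:main2} and completes the proof of Theorem \ref{thm:main}.\qed

\appendix

\section{Proof of Lemma \ref{lem:trunc}}\label{app:trunc}

First consider scalar functions on a flat torus of dimension $d-1$. Let $\mathcal P$ be the $L^2$ projection onto the convex set $\{|\nabla f|\le\mu\}$. Then $f=\mathcal Pe$ satisfies $\int(e-f)(\bar f-f)\le0$ for all $\bar f$ in this set.

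Let $f'=\mathcal Pe'$, and let $j$ be nondecreasing and $1$-Lipschitz. The gradients of $f-j(f-f')$ and $f'+j(f-f')$ are convex combinations of $\nabla f$ and $\nabla f'$, so both functions lie in the set. Adding the two variational inequalities gives
\[
\int(f-f')\,j(f-f')\le\int(e-e')\,j(f-f').
\]
By scaling and approximation we may take $j(r)=|r|^{a-2}r$. Thus $\mathcal P$ is a contraction in $L^a$. It fixes zero, so $\|f\|_{L^\infty}\lesssim\mu+\|e\|_{L^2}$. It commutes with translations, so $\|\nabla f\|_{L^2}\le\|\nabla e\|_{L^2}$.

Next, $|\nabla f|=\mu$ almost everywhere on $\{f\ne e\}$, as for Kantorovich potentials \cite{EG}. To see this, suppose that $e(x_0)>f(x_0)$ and that $f$ is differentiable at $x_0$ with $|\nabla f(x_0)|<\mu$. The function $f-f(x_0)+\mu\operatorname{dist}(\cdot,x_0)$ is nondecreasing along minimizing geodesics from $x_0$, and is positive in a punctured neighborhood of $x_0$. For small $\theta>0$, the competitor
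\[
\bar f=\max\big(f,\ f(x_0)+\theta-\mu\operatorname{dist}(\cdot,x_0)\big)
\]
therefore exceeds $f$ only on a neighborhood of $x_0$ where $e>f$. This contradicts the variational inequality. The case $e(x_0)<f(x_0)$ is symmetric. Consequently $|\{f\ne e\}|\le\mu^{-2}\|\nabla e\|_{L^2}^2$.

On $M$, take a finite partition of unity $\chi_i$ subordinate to charts with values in the flat torus. Take cutoffs $\bar\chi_i$ supported in the same charts and equal to one on $\operatorname{supp}\chi_i$. The map $\mathcal Te=\sum_i\bar\chi_i\mathcal P(\chi_ie)$, applied componentwise, has all the stated properties.\qed

\section{Proof of Lemma \ref{lem:shift}}\label{app:shift}

Let $\mathsf A=\nabla\Phi/\det\nabla\Phi$. Then $|\mathsf A-I|\lesssim|\nabla\xi|$ and $|\nabla\mathsf A|\lesssim|\nabla^2\xi|$. On the support of $\xi$ we have $|v^\sharp|\lesssim|r|\tn v$. The Piola transform preserves vanishing divergence, and
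\[
\tilde v\circ\Phi-v=(v^\flat\circ\Phi-v^\flat)+(\mathsf A-I)v^\sharp,\qquad z\circ\Phi=(\mathsf A-I)v^\sharp+v^\sharp-v^\sharp\circ\Phi .
\]
With \eqref{eq:ext} and \eqref{eq:comp}, these identities give the Lipschitz bound and the first and third estimates in \eqref{eq:sh1}. In particular,
\begin{equation}\label{eq:gradshift}
\|\nabla\tilde v\circ\Phi-\nabla v\|\lesssim\gamma\tn v .
\end{equation}

The restrictions of $\nabla v$ to $\Omega^\pm$ are bounded and extend to $W^{1,p}(\T)$. Pairs of points on the same side of $\Gamma$ contribute $O(h^2\tn v^2)$ to $\omega(\nabla v)^2$. Pairs on opposite sides contribute $O(h\tn v^2)$. As $\Phi$ is bi-Lipschitz, \eqref{eq:gradshift} gives the bound for $\omega(\nabla\tilde v)$.

If $x$ and $\Phi_\theta(x)$ lie on different sides of $\Gamma$, then $|r|\le|\xi(x)|\le|g(s)|+|r|/4$. Such points form a set of measure $O(\|g\|_{L^1})$. Elsewhere, apply \eqref{eq:comp} to the two extensions. This bounds the first term in \eqref{eq:sh2}, and \eqref{eq:gradshift} then bounds the second.

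Let primes refer to $g'$. Then
\[
(\tilde v-\tilde v')\circ\Phi=(\mathsf A-\mathsf A')v^\sharp+(v^\sharp+z')\circ\Phi'-(v^\sharp+z')\circ\Phi .
\]
This is bounded by $C(|r||\nabla(\xi-\xi')|+|\xi-\xi'|)\tn v$, so \eqref{eq:ext} gives \eqref{eq:sh3}.

Finally, for smooth $\psi$ we have $(z,\psi)=\int\nabla\Phi\,v^\sharp\cdot\psi\circ\Phi-v^\sharp\cdot\psi$. Its time derivative at fixed $g$ is
\[
\int\partial_tv^\sharp\cdot(\psi\circ\Phi-\psi)+(\nabla\xi\,\partial_tv^\sharp+\nabla\partial_t\xi\,v^\sharp)\cdot\psi\circ\Phi+\nabla\Phi\,v^\sharp\cdot(\nabla\psi\circ\Phi)\partial_t\xi .
\]
No interface term arises, because $v^\sharp$ vanishes on $\Gamma$. Since $\xi$ is a fixed function of $(s,r)$, we have $|\partial_t\xi|\lesssim|\nabla\xi|$ and $|\nabla\partial_t\xi|\lesssim|\nabla\xi|+|\nabla^2\xi|$. By \eqref{eq:ext}, \eqref{eq:comp} and $H^1\subset L^{p^*}$, each term is $O(\gamma D\|\psi\|_{H^1})$. This proves \eqref{eq:sh4}.\qed

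\section{Proof of Lemma \ref{lem:bad}}\label{app:bad}

Write $w=w^{n+1}$. If $d=2$, take $\mathcal G^n=0$. By \eqref{eq:t1} the integral is $O(Ah^{2/3}\|w\|_1)$, which suffices.

Let $d=3$. Let $r_1,\dots,r_N$ be the dyadic numbers in $[h^{0.45},h^{0.4}]$, so that $N$ is comparable to $|\log h|$. Put
\[
\lambda=\sqrt h\,N^{-1/4},\qquad y_i^n=e^n-H_{r_i^2}e^n .
\]
The spectral theorem gives
\begin{equation}\label{eq:square}
\sum_ir_i^{-2}\|y_i^n\|_{L^2}^2\lesssim\|\nabla e^n\|_{L^2}^2 .
\end{equation}
Let $\Theta(y)=\chi_0(|y|/\lambda)y$, where $\chi_0$ is smooth, vanishes on $[0,1]$, and equals one on $[2,\infty)$. Then $|\Theta(y)|\lesssim|y|^2/\lambda$, $|D\Theta|\lesssim1$ and $|D^2\Theta|\lesssim1/\lambda$. Define $\mathcal G^0=0$ and
\[
\mathcal G^n=\frac1N\sum_i\int_MF_k^{n-1}\cdot\Theta(y_i^n).
\]
By \eqref{eq:square}, $|\mathcal G^n|\lesssim h^{0.8}\lambda^{-1}\|e^n\|_{H^1}^2\le h^{1/4}\|e^n\|_{H^1}^2$.

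Fix $n\le l$. The bounded functions $m_i=D\Theta(y_i^n)^\top F_k^n$ vanish outside $O_i=\{|y_i^n|>\lambda\}$. They equal $F_k^n$ where $|y_i^n|\ge2\lambda$. By \eqref{eq:square},
\begin{equation}\label{eq:Oi}
\sum_ir_i^{-2}|O_i|\lesssim A\sqrt N,\qquad|O_i|\le h^{3/4}.
\end{equation}
Put $\psi=N^{-1}\sum_i(m_i-H_{r_i^2}m_i)$. Then $\|\psi\|_{L^\infty}\lesssim1$ and $\|\psi\|_{L^{4/3}}\lesssim\sqrt h$. Taylor's formula, \eqref{eq:Fk} and the symmetry of $H_t$ give
\[
\delta\mathcal G^n=\int_M\psi\cdot\delta e^n+O\big(\lambda^{-1}\|\delta e^n\|_{L^2}^2+\tau\gamma_n^2\big).
\]
Insert \eqref{eq:de}, and use \eqref{eq:t1}--\eqref{eq:t3} and $A\tau/\lambda=o(1)$. We find
\[
\frac{\delta\mathcal G^n}\tau=\int_{M_b}\psi\cdot J^nw+O\big(\sqrt h\|w\|_1+\gamma_n^2+o(1)\|w\|_1^2\big).
\]
It remains to show that $\int_{M_b}|F_k^n-\psi||J^nw|\lesssim\sqrt h\|w\|_1$. We write
\[
F_k^n-\psi=\frac1N\sum_iH_{r_i^2}m_i+\frac1N\sum_i(F_k^n-m_i).
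\]
The heat kernel $H_{r_i^2}$ is bounded by $Cr_i^{-2}$. By \eqref{eq:Oi}, the first average is thus $O(AN^{-1/2})$ uniformly. Its contribution is $O(A^2N^{-1/2}\sqrt h\|w\|_1)$.

For the second average it suffices to bound the integral of $|J^nw|$ over $M_b\cap\{|y_i^n|<2\lambda\}$, uniformly in $i$. The simplices with $k|\nabla_ke^n|>\lambda$ have total measure $O(Ah^2\sqrt N)$. They contribute $O(Ah^{3/2}\sqrt N\|w\|_1)$.

Let $s$ be one of the remaining points. The markers of its simplex lie within $C\lambda$ of $\bar X(s)$, where $\bar X=Y(t_n)+H_{r_i^2}e^n$. This map is uniformly bi-Lipschitz, because $\|H_{r_i^2}e^n\|_{W^{1,\infty}}\lesssim r_i^{-1}\sqrt{Ah}=o(1)$.

Divide $\T$ into cubes $\mathsf Q$ of side comparable to $\lambda$. Let $\mu_{\mathsf Q}$ be the measure of the set of remaining points with $\bar X(s)\in\mathsf Q$. Let $w_{\mathsf Q}$ be the maximum of $|w|$ within $C\lambda$ of $\mathsf Q$. Then
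\[
\mu_{\mathsf Q}\lesssim\lambda^2,\qquad\sum\mu_{\mathsf Q}\lesssim Ah,\qquad\sum w_{\mathsf Q}^6\lesssim h^{-3}\|w\|_1^6 .
\]
H\"older's inequality bounds the integral by
\[
C\sum\mu_{\mathsf Q}w_{\mathsf Q}\lesssim(\lambda^{2/5}Ah)^{5/6}h^{-1/2}\|w\|_1=A^{5/6}N^{-1/12}\sqrt h\,\|w\|_1 .
\]
All three contributions are $o(1)\sqrt h\|w\|_1$, since $N\to\infty$.\qed

\section{Proof of Lemma \ref{lem:dual}}\label{app:dual}

The splitting \eqref{eq:form} into a stationary potential and a smoother remainder is similar to the one used in \cite{TW}. Let $\mathbb P$ be the Leray projection and $f_1=f_*+U\cdot\nabla v+\nabla v^\top U$. With $\nabla\pi_0=(I-\mathbb P)f_1$ and $\int\pi_0=0$, problem \eqref{eq:dual} becomes
\begin{align}
-\partial_tv_0-\Delta v_0&=\mathbb Pf_1+S\eta+S'\eta+S\partial_t\eta,\label{eq:d1}\\
-\partial_t\eta+\mathcal LS_\Gamma\eta+\mathcal L(v_0\circ Y)&=g_*-\mathcal N,\label{eq:d2}
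\end{align}
with $(v_0,\eta)(t_l)=(-S(t_l)\psi_*,\psi_*)$.

\emph{Data.} The Sobolev embedding $W^{1/p,p'}(M)\subset L^q(M)$ gives $L^{q'}(M)\subset W^{-1/p,p}(M)$. The trace space for $L^2$ maximal regularity is $(\mathbb E_0,\mathbb E_1)_{1/2,2}$. It consists of the pairs in $B^1_{p,2}(\T)\times B^{1/2-1/p}_{p,2}(M)$ whose first component is divergence free. We have $H^{\alpha_p}\subset B_{p,2}^{1/2-1/p}\subset L^p$ on $M$. By duality with the trace theorem, $S$ maps $L^p(M)$ into $W^{1+\theta,p}(\T)\subset B^1_{p,2}(\T)$ for $0<\theta<1/p$. So the terminal value is bounded in the trace space.

\emph{Principal part.} Let $\kappa_0\ne0$ be a cotangent vector, transported to $\Gamma$. Up to a positive factor, the principal symbol of $S_\Gamma$ is
\[
\int_\R\frac1{|\kappa|^2}\Big(I-\frac{\kappa\otimes\kappa}{|\kappa|^2}\Big)d\lambda,\qquad\kappa=\kappa_0+\lambda\nu .
\]
This matrix is symmetric and positive definite. By (A2), so is the principal symbol of $\mathcal L$. Hence $\mathcal LS_\Gamma$ is a classical operator of order one whose principal symbol has positive eigenvalues.

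After adding a constant, such an operator has a bounded $H^\infty$ calculus of angle less than $\pi/2$ on $W^{-1/p,p}(M)$, with domain $W^{1-1/p,p}(M)$ \cite{ES,BSS}. It therefore has maximal $L^2$ regularity in time \cite[Chapter 4]{PS}. A norm-continuous family of operators with a common domain, each having maximal regularity, has nonautonomous maximal regularity \cite{PSch}. This applies to $\mathcal L(t)S_\Gamma(t)$.

The heat equation has maximal regularity in $L^p_{\rm div}$. The map $v_0\mapsto\mathcal L(v_0\circ Y)$ is uniformly bounded from $W^{2,p}$ to $W^{-1/p,p}$ and strongly continuous in $t$. Solving first for $v_0$ and then for $\eta$, we see that the left sides of \eqref{eq:d1}--\eqref{eq:d2} form a system with maximal regularity in $(\mathbb E_0,\mathbb E_1)$.

\emph{Lower-order terms.} Replace $\partial_t\eta$ in \eqref{eq:d1} by its value from \eqref{eq:d2}. This gives an equivalent system. For small $\theta>0$, the following maps are bounded uniformly in $t$:
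\begin{gather*}
S:W^{-1/p-\theta,p}(M)\to L^p(\T),\qquad S':W^{-1/p,p}(M)\to L^p(\T),\\
\nabla S:W^{-1/p,p}(M)\to L^p(\T),\qquad(v_0,\eta)\mapsto\mathcal N:\ W^{2-\theta,p}\times W^{1-1/p-\theta,p}\to L^p(M).
\end{gather*}
The first three bounds follow by duality with the trace theorem, since $S$ gains two derivatives on $\T$. The last follows from the structure of $\mathcal N$ described after \eqref{eq:EM}.

Apart from the data, the right sides are therefore bounded in $\mathbb E_0$ by
\[
C\big(\|v_0\|_{W^{2-\theta,p}}+\|\eta\|_{W^{1-1/p-\theta,p}}\big)\le\theta'\|(v_0,\eta)\|_{\mathbb E_1}+C_{\theta'}\|(v_0,\eta)\|_{\mathbb E_0}
\]
for every $\theta'>0$. The contraction principle now solves the system on time intervals of a fixed length. Finitely many such steps give the solution on $(0,t_l)$, with bounds independent of $l$. The bound for $\pi_0$ follows from its definition.\qed

\end{document}
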